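\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\numberwithin{equation}{thm}

\title{Integral motives of birational Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In each odd dimension $n\geq 9$, we construct two birational
projective Calabi--Yau manifolds whose integral Hodge structures of
weight $n$ are not isomorphic. This disproves the conjecture that
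$K$-equivalent varieties have isomorphic integral Chow motives.
In dimension $9$, the two motives become isomorphic once the
coefficients are localized at any finite set of primes.
The obstruction is a unit of $\ZZ/12$, attached to a flop built from
the octonions.
\end{abstract}

\maketitle
\tableofcontents

A variety may have several minimal models, and one would like to know
how much of their cohomology they share. Two smooth projective varieties
$X$ and $X'$ are called \emph{$K$-equivalent} if some smooth projective
variety maps birationally onto both, with the same relative canonical
divisor. Birational Calabi--Yau manifolds are the basic example.
Batyrev \cite{Bat} showed that these have the same Betti numbers.
Kontsevich's motivic integration, developed by Denef and Loeser
\cite{DL}, shows that $K$-equivalent varieties have the same Hodge
numbers, and even isomorphic rational Hodge structures.

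These arguments take place in a Grothendieck group, and they do not
produce a map from one cohomology to the other. Wang \cite{Wang}
proposed that such a map should come from an algebraic correspondence.
The integral form of this prediction is stated as follows by Zargar
\cite[Conj.~7.3]{Zar}.

\begin{conj}
Two $K$-equivalent smooth projective varieties have isomorphic Chow
motives with integral coefficients.
\end{conj}

There is a good deal of evidence for it. The comparison of Hodge
structures in dimension three goes back to Koll\'ar's study of flops
\cite{Kol}. Lee, Lin and Wang \cite{LLW} proved that the graph of an
ordinary flop is an isomorphism of motives. The case of hyperk\"ahler
varieties follows from the work of Huybrechts \cite{Huy} and Rie\ss\
\cite{Riess}. More recently, one of the integral consequences of the
conjecture has been established in general: the abelian groups
$H^i(X,\ZZ)$ and $H^i(X',\ZZ)$ are isomorphic. This is due to McLean
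\cite{McL} for Calabi--Yau manifolds, and to Satriano and Sundbo
\cite{SS} for arbitrary $K$-equivalences over $\CC$.

\bigskip

We show here that the conjecture is false, and that the latter
isomorphisms cannot in general be chosen to respect Hodge structures.
For each odd $n\geq 9$, we construct birational simply connected
projective Calabi--Yau manifolds $X$ and $X'$ of dimension $n$ such that
$$H^n(X,\ZZ)\not\simeq H^n(X',\ZZ)$$
as Hodge structures (Corollary \ref{cor:hodge}). Both groups are torsion
free, and no compatibility with the intersection forms is required.
Products give counterexamples with trivial canonical bundle in every
dimension $\geq 9$, as well as arbitrarily large finite sets of
$K$-equivalent varieties with pairwise distinct motives
(Corollary \ref{cor:products}). There are also counterexamples to the
conjecture which are defined over $\QQ$ (Corollary \ref{cor:Q}).
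The conjecture with rational coefficients is not affected. In fact, for
$n=9$, our two motives are isomorphic with coefficients in
$\ZZ_{(\ell)}$ for every prime $\ell$ (Proposition \ref{prop:local}).
We do not know whether the bound $9$ can be lowered.

The varieties $X$ and $X'$ differ by a flop of Kanemitsu's type
$G_2^\dagger$ \cite{Kan}, performed along a hypersurface $C$ of odd
dimension. Their middle cohomology is obtained by gluing two pieces
modulo $12$: the middle cohomology of $C$, and a lattice coming from the
common open part. The pieces are the same on both sides, but the flop
multiplies the gluing map by $-5$ (Theorem \ref{thm:comparison}).
A monodromy argument then shows that an isomorphism would act on each
piece by a sign, whereas $-5\not\equiv\pm1$ modulo $12$.

Two ingredients have precedents. The same unit of $\ZZ/12$, up to sign,
acts on discriminant groups of K3 surfaces of degree $12$. Hassett and
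Lai \cite{HL} used this to tell such surfaces apart, and so did Kapustka
and Rampazzo \cite{KR}, whose surfaces come from the correspondence
recalled in Section \ref{sec:oct}. The failure of cancellation for
integral Hodge structures is known from Shioda's examples of abelian
varieties \cite{Shi}. The point of the present article is that such a
failure can be realized by a flop.

\section*{Conventions}

Varieties are defined over $\CC$ unless another field is named.
Cohomology is singular cohomology, with integral coefficients when none
are written. For a vector bundle or a vector space $\cE$, we denote by
$\PP(\cE)$ the space of its rank one quotients. A Calabi--Yau manifold of
dimension $n$ is a simply connected smooth projective variety $X$ with
trivial canonical bundle and $H^i(X,\cO_X)=0$ for $0<i<n$. A property of
a \emph{very general} point is one which holds outside a meagre subset.

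We write $M(X)_R$ for the Chow motive of $X$ with coefficients in a ring
$R$, and $M(X)$ when $R=\ZZ$. An isomorphism $M(X)\simeq M(X')$ induces
isomorphisms of integral Hodge structures in all degrees.

\section{Null octonions}\label{sec:oct}

\begin{num}
Let $V$ be the $7$-dimensional space of complex octonions of trace zero.
It has a nondegenerate symmetric bilinear form with
$x^2=-\langle x,x\rangle$. For $x,y\in V$, one has
$$xy=-\langle x,y\rangle+x\times y\, ,$$
where $x\times y\in V$, and the operator $y\mapsto x\times y$ is
skew-adjoint. We will also use the alternative laws $x(xy)=x^2y$ and
$(xy)y=xy^2$.
\end{num}

\begin{lm}\label{lm:ann}
Let $x\in V$ be nonzero and isotropic. Then $\cK_x=\{y\in V\mid xy=0\}$
is totally isotropic of dimension $3$. The operator $y\mapsto x\times y$
has kernel $\cK_x$ and image $\cK_x^\perp$.
\end{lm}

\begin{proof}
The relation $x(xy)=0$ gives $x\times(x\times y)=\langle x,y\rangle x$.
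Hence $x\times y=0$ implies $\langle x,y\rangle=0$, so that the kernel is
$\cK_x$. The image is then $\cK_x^\perp$ by skew-adjointness. As the
square of the operator has rank one, we have $\dim\cK_x\geq 3$. Finally,
for $y\in\cK_x$, we have $0=(xy)y=-\langle y,y\rangle x$. Thus $\cK_x$ is
totally isotropic, and its dimension is at most $3$.
\end{proof}

\begin{num}\label{num:F}
Let $Q$ be the $5$-dimensional quadric of isotropic lines in $V$. Its
cohomology is free, with basis $1,h,h^2,\varpi,\lambda,h\lambda$, where
$h$ is the hyperplane class, $\varpi$ the class of a plane, and $\lambda$
the class of a line. One has
$$h^3=2\varpi\, ,\qquad h\varpi=\lambda\, .$$
The spaces $\cK_x$ form a subbundle $\cK$ of $V\otimes\cO_Q$. We put
$$F=\{([x],[y])\in Q\times Q\mid xy=0\}\, .$$
Conjugation shows that $xy=0$ if and only if $yx=0$, so $F$ is stable
under the exchange of factors. Each projection identifies $F$ with
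$\PP(\cK^\vee)$. In particular, $F$ is smooth of dimension $7$ and simply
connected, and its cohomology is free and concentrated in even degrees.

We keep the names $h,\varpi,\lambda$ for the pullbacks of these classes
along the first projection, and write $h',\varpi',\lambda'$ for their
pullbacks along the second one. We put
$$\xi=h+h'\, ,\qquad \cE=\cK^\vee(1)\, .$$
The line bundle $\cO(\xi)$ is very ample. For either projection, it is
the tautological quotient bundle of $F\simeq\PP(\cE)$.
\end{num}

\begin{prop}\label{prop:twelve}
With the notations above, the following assertions hold.
\begin{enumerate}
\item One has $c_1(\cE)=5h$ and $c_3(\cE)=12\varpi$.
\item The group $H^8(F)/\xi H^6(F)$ is cyclic of order $12$, generated by
$\lambda$. In this group, $\lambda'=-5\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $a_i=c_i(\cK^\vee)$. Since $(V\otimes\cO_Q)/\cK^\perp\simeq\cK^\vee$,
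we have $c_1(\cK^\perp)=-a_1=c_1(\cK)$. Lemma \ref{lm:ann} provides an
exact sequence
$$0\to\cK\to V\otimes\cO_Q\to\cK^\perp(1)\to 0\, ,$$
whence $a_1=2h$. The line bundle $\cK^\perp/\cK$ has zero first Chern
class, so $c(\cK)c(\cK^\vee)=1$. This gives $2a_2=a_1^2$ and
$a_2^2=2a_1a_3$, that is, $a_2=2h^2$ and $a_3=h^3$. Therefore
$c_1(\cE)=a_1+3h=5h$ and
$$c_3(\cE)=h^3+a_1h^2+a_2h+a_3=6h^3=12\varpi\, .$$

The projective bundle formula for $\PP(\cE)$ identifies the ring
$H^*(F)/(\xi)$ with $H^*(Q)/(c_3(\cE))$. Its part of degree $8$ is thus
$\ZZ\lambda/12\ZZ\lambda$. The same formula for $\PP(\cK^\vee)$, whose
tautological class is $h'$, gives the relation
$$h'^3-2hh'^2+2h^2h'-h^3=0\, .$$
As $H^6(F)$ has no torsion, we may divide by $2$:
$$\varpi'=\varpi+hh'^2-h^2h'\, .$$
Modulo $\xi$ we have $h'=-h$, so $\varpi'=\varpi+2h^3=5\varpi$ and
$\lambda'=h'\varpi'=-5\lambda$.
\end{proof}

\begin{rem}
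The bundle $\cK^\vee$ is an Ottaviani bundle \cite{Ott}, and $F$ is the
roof of type $G_2^\dagger$ of \cite{Kan}. The K3 surfaces of \cite{KR}
mentioned in the introduction are zero loci of sections of $\cE$.
\end{rem}

\section{A flop between hypersurfaces}

\begin{num}\label{num:ambient}
For the rest of the article, we fix an odd integer $m\geq1$ and an
integer $d\geq4$, and we put
$$n=m+8\, .$$
Let $W=H^0(F,\cO(\xi))$ and $S=\CC^{m+2}$. The space
$\PP=\PP(W\oplus S)$ contains $\PP(S)\simeq\PP^{m+1}$, and the linear
projection $\PP-\PP(S)\to\PP(W)$ is a vector bundle. Let $A^\circ$ be the
preimage of $F\subset\PP(W)$. It is a smooth locally closed subvariety of
$\PP$ of dimension $n+1$, homotopy equivalent to $F$.

We compactify $A^\circ$ by the projective bundles
$$\tilde A=\PP_F\big(\cO(\xi)\oplus(S\otimes\cO_F)\big)\, ,\qquad
A=\PP_Q\big(\cE\oplus(S\otimes\cO_Q)\big)\, ,$$
where the first projection $F\to Q$ is used to identify $F$ with
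$\PP(\cE)$. Both map to $\PP$. We write $\eta$ for the hyperplane class
of $\PP$ and for all its pullbacks. The complement of $A^\circ$ in $A$ is
$Q\times\PP(S)$, with normal bundle $\cE^\vee(\eta)$. Fibrewise linear
projection shows that $\tilde A$ is the blow-up of $A$ along this
subvariety. The exceptional divisor is $F\times\PP(S)$, and its class is
$\eta-\xi$. Since $K_Q=-5h$, Proposition \ref{prop:twelve} gives
\begin{equation}\label{eq:KA}
K_A=-(m+5)\eta\, .
\end{equation}
The second projection $F\to Q$ gives another compactification $A'$ of
$A^\circ$, and a blow-down $\tilde A\to A'$ with the same exceptional
divisor.
\end{num}

\begin{df}\label{df:X}
Let $f$ be a form of degree $d$ on $\PP$. We denote by
$$X_f\subset A\, ,\quad X'_f\subset A'\, ,\quad
\tilde X_f\subset\tilde A\, ,\quad U_f\subset A^\circ\, ,\quad
C_f\subset\PP(S)$$
its zero schemes. We let $B$ be the set of forms $f$ such that $U_f$ and
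$C_f$ are smooth hypersurfaces. When $f$ is fixed, we omit it from the
notations.
\end{df}

\begin{num}\label{num:flop}
If $C$ is a smooth hypersurface, then $X$ is smooth along
$Z=Q\times C$ and transverse to $Q\times\PP(S)$, and the same holds for
$X'$. In particular, $B$ is a Zariski open subset of the space of forms.
It is nonempty by Bertini's theorem.

Let $f\in B$. The varieties $X$, $X'$ and $\tilde X$ are smooth
projective compactifications of $U$, of dimension $n$. The morphisms
$$X\xleftarrow{\ \sigma\ }\tilde X\xrightarrow{\ \sigma'\ }X'$$
are the blow-ups of $Z=X-U$ and $Z'=X'-U$, two copies of $Q\times C$ of
codimension $3$. They have the same exceptional divisor $E=F\times C$.
Both relative canonical divisors are equal to $2E$, so \emph{$X$ and $X'$
are $K$-equivalent}.

By Ehresmann's theorem, the pairs $(X,Z)$, $(X',Z')$ and $(\tilde X,E)$
form topologically locally trivial families over $B$. The group
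$$G=\pi_1(B,f)$$
therefore acts on the cohomology of all these spaces, compatibly with
pullbacks and Gysin maps.
\end{num}

\begin{lm}\label{lm:lefschetz}
For $f\in B$, the variety $U$ is connected and simply connected, and
$H^n(U)$ is torsion free.
\end{lm}

\begin{proof}
As $B$ is connected, we may assume that $f$ is general. We use the
Lefschetz theorem for quasi-projective varieties
\cite[Part II, 1.2]{GM}: if $Y$ is a smooth connected locally closed
subvariety of a projective space and $H$ is a general hyperplane, the
pair $(Y,Y\cap H)$ is $(\dim Y-1)$-connected. After a Veronese embedding,
it shows that $(A^\circ,U)$ is $n$-connected. This gives the first
assertion, as well as an isomorphism $H_{n-1}(U)\simeq H_{n-1}(F)$. The
latter group is free, and the universal coefficient theorem concludes.
\end{proof}

\begin{prop}\label{prop:CY}
Let $f\in B$. If $d=m+5$, then $X$ and $X'$ are Calabi--Yau manifolds. If
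$d>m+5$, they are minimal models of general type.
\end{prop}

\begin{proof}
By \eqref{eq:KA} and adjunction, $K_X=(d-m-5)\eta$, and $\eta$ is nef and
big on $X$. The variety $X$ is simply connected because $U$ is. For
$d=m+5$, the ideal of $X$ in $A$ is isomorphic to $\omega_A$. As
$H^i(A,\cO_A)=0$ for $i>0$, Serre duality gives $H^i(X,\cO_X)=0$ for
$0<i<n$. The case of $X'$ is symmetric.
\end{proof}

\begin{rem}
The exchange of factors of $F$ induces a linear automorphism $\tau$ of
$W\oplus S$, and $X'_f\simeq X_{\tau f}$. So $X$ and $X'$ are also
deformation equivalent.
\end{rem}

\section{Comparison of the middle cohomology groups}

\begin{num}\label{num:maps}
We fix $f\in B$ and put
$$\Lambda=H^n(X)\, ,\qquad\Lambda'=H^n(X')\, ,\qquad J=H^m(C)\, .$$
The cohomology of the smooth hypersurface $C$ is torsion free. Its only
nonzero part of odd degree is $J$, and $J\neq0$ because $d\geq3$. In
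particular $\eta J=0$. The K\"unneth formula gives
\begin{align*}
H^{n-6}(Z)&=h\otimes J\, , & H^n(Z)&=\lambda\otimes J\, ,\\
H^{n-2}(E)&=H^6(F)\otimes J\, , & H^n(E)&=H^8(F)\otimes J\, .
\end{align*}
Let $i:Z\to X$ be the inclusion. We define $G$-equivariant maps
$\iota:J\to\Lambda$ and $\rho:\Lambda\to J$ by
$$\iota(a)=i_*(h\otimes a)\, ,\qquad i^*(x)=\lambda\otimes\rho(x)\, ,$$
and we let $r:\Lambda\to H^n(U)$ be the restriction. The maps $\iota'$,
$\rho'$, $r'$ are defined in the same way from $X'$.
\end{num}

The following statement describes $\Lambda$ and $\Lambda'$ as two gluings
of the same pair of lattices.

\begin{thm}\label{thm:comparison}
The maps $r$ and $r'$ have the same image $\bar\Lambda$, and the
following properties hold.
\begin{enumerate}
\item There are exact sequences of free abelian groups
$$0\to J\xrightarrow{\iota}\Lambda\xrightarrow{r}\bar\Lambda\to0\, ,
\qquad
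0\to J\xrightarrow{\iota'}\Lambda'\xrightarrow{r'}\bar\Lambda\to0\, .$$
\item The maps $\rho$ and $\rho'$ are surjective, and
$\rho\iota=\rho'\iota'=-12$.
\item If $x\in\Lambda$ and $x'\in\Lambda'$ satisfy $r(x)=r'(x')$, then
$$\rho(x)+5\rho'(x')\in 12J\, .$$
\end{enumerate}
\end{thm}

\begin{proof}
The maps $\sigma^*$ and $\sigma_*$ commute with restriction to $U$. Hence
the image of $r$ is the image of $H^n(\tilde X)$ in $H^n(U)$, and so is
the image of $r'$. By symmetry, it is enough to prove (1) and (2) for
$X$.

The normal bundle of $Z$ in $X$ is $\cE^\vee(\eta)$. Since $\eta J=0$,
the self-intersection formula and Proposition \ref{prop:twelve}~(1) give
$$i^*i_*(h\otimes a)=-c_3(\cE)h\otimes a=-12\lambda\otimes a\, .$$
Thus $\rho\iota=-12$, and $\iota$ is injective. The Gysin sequence
$$H^{n-6}(Z)\to H^n(X)\to H^n(U)$$
now yields the exact sequence in (1). The group $\bar\Lambda$ is free by
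Lemma \ref{lm:lefschetz}. Therefore $\Lambda$ is free, and
$i_*:H^{n-6}(Z)\to H^n(X)$ is a split injection. Its transpose under the
Poincar\'e dualities of $X$ and $Z$ is $i^*:H^n(X)\to H^n(Z)$. All these
groups being free, $i^*$ is surjective, which proves (2).

Let $x$ and $x'$ be as in (3), and let $j:E\to\tilde X$ be the inclusion.
The class $\sigma^*x-\sigma'^*x'$ vanishes on $U$, so it is equal to
$j_*(y)$ for some $y\in H^6(F)\otimes J$. Restricting to $E$, we get
$$\lambda\otimes\rho(x)-\lambda'\otimes\rho'(x')
=(\eta-\xi)y=-\xi y\, .$$
By Proposition \ref{prop:twelve}~(2), the quotient
$\big(H^8(F)/\xi H^6(F)\big)\otimes J$ is isomorphic to $J/12J$, and the
image there of the left hand side is $\rho(x)+5\rho'(x')$. The image of
the right hand side is zero.
\end{proof}

\section{Monodromy and the non-isomorphism theorem}

Here is the main result of this article, in its topological form.

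\begin{thm}\label{thm:main}
Let $f\in B$. No isomorphism of abelian groups $H^n(X)\to H^n(X')$ is
equivariant under a subgroup of finite index of $G=\pi_1(B,f)$.
\end{thm}

We postpone the proof to Section \ref{subsec:proof}, and first deduce the
statements on Hodge structures and motives.

\begin{num}\label{num:deligne}
We will use the following consequence of \cite[Prop.~7.5]{DelK3}. Let two
polarizable variations of integral Hodge structure be given on a smooth
connected variety. Then, at a very general point, every morphism of Hodge
structures between their fibres is equivariant under a subgroup of finite
index of the fundamental group.
\end{num}

\begin{cor}\label{cor:hodge}
For very general $f\in B$, the integral Hodge structures $H^n(X)$ and
$H^n(X')$ are not isomorphic, and neither are the motives $M(X)$ and
$M(X')$. In particular, in each odd dimension $n\geq9$, there exist
birational Calabi--Yau manifolds with non-isomorphic integral Hodge
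structures and non-isomorphic integral Chow motives.
\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{thm:main} and paragraph
\ref{num:deligne}. For the second one, take $m=n-8$ and $d=m+5$, and
apply Proposition \ref{prop:CY}.
\end{proof}

\begin{num}
If we start from the split octonion algebra over $\QQ$, the variety $B$
and the families $X_f$ and $X'_f$ are defined over $\QQ$.
\end{num}

\begin{cor}\label{cor:Q}
There exists $f\in B(\QQ)$ such that the $K$-equivalent $\QQ$-varieties
$X_f$ and $X'_f$ have non-isomorphic integral Chow motives, even after
extension of scalars to $\CC$.
\end{cor}

\begin{proof}
We follow the specialization method of Terasoma \cite{Ter}. The \'etale
fundamental group of $B_\QQ$ acts on
$H^n(X,\ZZ_2)\oplus H^n(X',\ZZ_2)$ through a compact $2$-adic Lie group
$\Gamma$. By Hilbert's irreducibility theorem in the form given in
\cite[10.6]{Serre}, for all $f\in B(\QQ)$ outside a thin set, the action
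of $\mathrm{Gal}(\bar\QQ/\QQ)$ on the fibre at $f$ still has image
$\Gamma$. Choose such an $f$.

An isomorphism of motives over $\CC$ would give an isomorphism
$\varphi:H^n(X)\to H^n(X')$ induced by an algebraic cycle. After
specialization, we may assume that this cycle is defined over a number
field. Then $\varphi\otimes\ZZ_2$ is equivariant under an open subgroup
of $\Gamma$. As $G$ acts through $\Gamma$, this contradicts
Theorem \ref{thm:main}.
\end{proof}

\subsection{Groups generated by transvections}

\begin{df}
Let $\Pi$ be a group generated by a given conjugacy class $\Sigma$. A
finite dimensional rational representation $N$ of $\Pi$ is \emph{of
Lefschetz type} if, for $\gamma\in\Sigma$, the endomorphism $\gamma-1$ of
$N$ has square zero and rank at most one. We then put
$N_{\mathrm{van}}=\sum_{\gamma\in\Sigma}(\gamma-1)N$.
\end{df}

\begin{lm}\label{lm:transvections}
Let $N$ and $N'$ be representations of $\Pi$ of Lefschetz type.
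\begin{enumerate}
\item A linear map $N\to N'$ which is equivariant under a subgroup of
finite index is equivariant under $\Pi$.
\item If $N=N_{\mathrm{van}}$, every $\Pi$-equivariant endomorphism of
$N$ is a scalar.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\gamma\in\Sigma$. Some power $\gamma^k$, with $k>0$, lies in the
given subgroup, and $\gamma^k=1+k(\gamma-1)$ on both $N$ and $N'$. This
proves (1).

For (2), we may assume that $N\neq0$, so that $(\gamma-1)N$ is a line. An
equivariant endomorphism preserves this line. The corresponding
eigenspace is stable under $\Pi$, and so contains
$g(\gamma-1)N=(g\gamma g^{-1}-1)N$ for all $g\in\Pi$. These lines span
$N$.
\end{proof}

\begin{num}\label{num:PL}
Let us recall the classical source of such representations; see
\cite[Chap.~2 and~3]{Voi}. The fundamental group of the complement of an
irreducible hypersurface $\Delta$ in an affine space is generated by the
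meridians around $\Delta$, which form one conjugacy class. Suppose that
$\Delta$ is the discriminant of a projective family of varieties of odd
dimension with smooth total space, and that the only singularity of the
general fibre over $\Delta$ is one ordinary double point. By the
Picard--Lefschetz formula, a meridian acts trivially outside the middle
degree. In the middle degree it acts by
$x\mapsto x\pm\langle x,\delta\rangle\delta$, where
$\langle\delta,\delta\rangle=0$ because the intersection form is
alternating. The middle rational cohomology is thus of Lefschetz type.

This applies to the space $B_C$ of equations of smooth hypersurfaces of
degree $d$ in $\PP(S)$. In that case the vanishing cycles span $J_\QQ$,
because $H^m(\PP(S))=0$. Moreover, $B$ is a dense Zariski open subset of
a vector bundle over $B_C$, so that $G\to\pi_1(B_C)$ is surjective.
Lemma \ref{lm:transvections} then gives:
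\end{num}

\begin{lm}\label{lm:J}
An endomorphism of $J_\QQ$ which is equivariant under a subgroup of
finite index of $G$ is a scalar.\qed
\end{lm}

\subsection{Deformations with fixed centre}

\begin{num}
Let $L$ be the affine space of forms of degree $d$ on $\PP$ which have
the same restriction to $\PP(S)$ as $f$. We put
$$\Delta=L-(L\cap B)\, ,\qquad G_0=\pi_1(L-\Delta,f)\, .$$
The group $G_0$ maps to $G$, and it acts trivially on $J$. For any
$g\in L$, we have $C_g=C$. The singular points of $X_g$ and of $X'_g$ are
therefore exactly those of $U_g$.
\end{num}

\begin{lm}\label{lm:discriminant}
The set $\Delta$ is an irreducible hypersurface in $L$. For general
$g\in\Delta$, the only singularity of $U_g$ is one ordinary double point.
\end{lm}

\begin{proof}
Let $x\neq y$ be points of $A^\circ$, and choose $w\in W$ which vanishes
at neither. The direction of $L$ contains all the products of $w$ with a
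form of degree $d-1$. Since $d-1\geq3$, these products realize arbitrary
$2$-jets at $x$, and also arbitrary pairs of $1$-jets at $x$ and $y$.

It follows that the set $I$ of pairs $(x,g)$ such that $x$ is a singular
point of $U_g$ is a bundle of affine spaces over $A^\circ$. It is
irreducible, of dimension
$$(n+1)+\dim L-(n+2)=\dim L-1\, .$$
The pairs with degenerate Hessian form a proper closed subset of $I$.
The same count shows that the forms with two distinct singular points lie
in a subset of dimension at most $\dim L-2$. Finally, $I\to L$ is
quasi-finite at a pair with nondegenerate Hessian, and its image is the
closed set $\Delta$. Both assertions follow.
\end{proof}

\begin{prop}\label{prop:vanishing}
The representation $\Lambda_\QQ$ of $G_0$ is of Lefschetz type with
respect to the class of meridians, and
$$\Lambda_\QQ^{G_0}=\iota(J_\QQ)\, ,\qquad
(\Lambda_\QQ)_{\mathrm{van}}=\ker(\rho_\QQ)\neq0\, .$$
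The space $\Lambda_\QQ$ is the direct sum of these two subspaces. The
same assertions hold for $\Lambda'$, $\iota'$ and $\rho'$.
\end{prop}

\begin{proof}
Let $\cX\subset A\times L$ be the total space of the family $(X_g)$. It
is smooth along $Z\times L$ because the fibres are. The complement
$\cX-(Z\times L)$ is a bundle of affine spaces over $A^\circ$. Thus $\cX$
is smooth, and the first assertion follows from
Lemma \ref{lm:discriminant} and paragraph \ref{num:PL}.

This description also shows that
$$H^n(\cX-(Z\times L))\simeq H^n(F)=0\, ,$$
since $n$ is odd. Every class in $H^n(\cX)$ is then in the image of the
Gysin map of $Z\times L$, and its restriction to $X$ lies in $\iota(J)$.
Now Deligne's invariant cycle theorem \cite[Th.~4.1.1]{DelH} says that a
monodromy invariant rational class on a fibre of a smooth projective
family extends to any smooth compactification of the total space. We
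apply it over $L-\Delta$, with a compactification which contains $\cX$,
and obtain $\Lambda_\QQ^{G_0}\subset\iota(J_\QQ)$. The reverse inclusion
holds because $G_0$ acts trivially on $J$.

For the same reason, $(\Lambda_\QQ)_{\mathrm{van}}$ is contained in
$\ker(\rho_\QQ)$. Its orthogonal for the intersection form is
$\Lambda_\QQ^{G_0}$, so its codimension is the rank of $J$. This is also
the codimension of $\ker(\rho_\QQ)$, and the two spaces coincide. The
direct sum decomposition comes from $\rho\iota=-12$. If $\ker(\rho_\QQ)$
were zero, the free group $\bar\Lambda$ would vanish and the image of
$\rho$ would be $12J$, contrary to Theorem \ref{thm:comparison}~(2).
\end{proof}

\subsection{Proof of the theorem}\label{subsec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that $\varphi:\Lambda\to\Lambda'$ is an isomorphism which is
equivariant under a subgroup of finite index of $G$. By
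Proposition \ref{prop:vanishing} and Lemma \ref{lm:transvections}~(1), it
is equivariant under $G_0$. It thus maps $\iota(J_\QQ)$ onto
$\iota'(J_\QQ)$, and $\ker(\rho_\QQ)$ onto $\ker(\rho'_\QQ)$. In view of
Theorem \ref{thm:comparison}~(1), there are automorphisms $\alpha$ of $J$
and $\beta$ of $\bar\Lambda$ such that
$$\varphi\iota=\iota'\alpha\, ,\qquad r'\varphi=\beta r\, .$$

The map $\alpha$ is a scalar by Lemma \ref{lm:J}. The representation
$\bar\Lambda_\QQ$ of $G_0$ is of Lefschetz type, and it is equal to
$(\bar\Lambda_\QQ)_{\mathrm{van}}$ by Proposition \ref{prop:vanishing}.
Hence $\beta$ is a scalar by Lemma \ref{lm:transvections}~(2). As
$\alpha$ and $\beta$ are automorphisms of nonzero lattices, we have
$$\alpha=\pm1\, ,\qquad\beta=\pm1\, .$$
Moreover $\rho'\varphi=\alpha\rho$. Indeed, both sides vanish on
$\ker(\rho_\QQ)$, and both give $-12\alpha$ when composed with $\iota$.

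Let $x\in\Lambda$, and put $x'=\beta\varphi(x)$. Then $r'(x')=r(x)$ and
$\rho'(x')=\alpha\beta\rho(x)$. Theorem \ref{thm:comparison}~(3) gives
$$(1+5\alpha\beta)\,\rho(x)\in12J\, .$$
Since $\rho$ is surjective and $J$ is a nonzero free abelian group, $12$
must divide $1+5\alpha\beta$. But this integer is $6$ or $-4$.
\end{proof}

\subsection{Products}

\begin{cor}\label{cor:products}
In the following statements, cohomology is taken modulo torsion.
\begin{enumerate}
\item Let $(f_1,\dots,f_s)$ be very general in $B^s$. The $2^s$ products
$Y_1\times\dots\times Y_s$, with $Y_a\in\{X_{f_a},X'_{f_a}\}$, are
$K$-equivalent, and their integral Hodge structures $H^{sn}$ are pairwise
non-isomorphic.
\item Let $(f,D)$ be a very general pair made of an element of $B$ and a
smooth plane cubic. The integral Hodge structures $H^{n+1}(X\times D)$
and $H^{n+1}(X'\times D)$ are not isomorphic.
\end{enumerate}
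In particular, in every dimension $\geq9$, there are birational smooth
projective varieties with trivial canonical bundle whose integral Chow
motives are not isomorphic.
\end{cor}

\begin{proof}
Products of $K$-equivalent varieties are $K$-equivalent. After reordering
the factors, two of the varieties to be compared have the form
$X\times Y$ and $X'\times Y'$. Let $\varphi$ be an isomorphism between
their middle Hodge structures. By paragraph \ref{num:deligne}, it is
equivariant under a subgroup of finite index of the fundamental group of
the product of the parameter spaces.

For each factor other than the first, choose a meridian $\gamma_a$ as in
Proposition \ref{prop:vanishing}, or a meridian around the locus of nodal
cubics in case (2). On the total rational cohomology of this factor,
$\gamma_a-1$ has square zero, and its image is a line in the middle
degree. The proof of Lemma \ref{lm:transvections}~(1) shows that
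$\varphi$ commutes with each $\gamma_a$, hence with
$\nu=\prod_a(\gamma_a-1)$.

The image of $\nu$ on $H^*(Y,\QQ)$ is spanned by a primitive integral
class $y$ of middle degree, and similarly we get a class $y'$ on $Y'$. By
the K\"unneth formula, the saturation of the image of $\nu$ in the middle
cohomology of $X\times Y$ is $\Lambda\otimes y$. Therefore $\varphi$
restricts to an isomorphism $\Lambda\otimes y\to\Lambda'\otimes y'$,
equivariant under a subgroup of finite index of $G$. This contradicts
Theorem \ref{thm:main}. The last assertion follows on taking $d=m+5$.
\end{proof}

\section{Semi-local coefficients}

We end by showing that, in dimension $9$, the difference between the two
motives cannot be detected one prime at a time.

\begin{prop}\label{prop:local}
Assume that $m=1$, and let $f\in B$. Let $R$ be either $\QQ$ or the
localization of $\ZZ$ at a finite set of primes. Then
$M(X)_R\simeq M(X')_R$.
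\end{prop}

\begin{proof}
Manin's blow-up formula \cite{Man}, applied to $\sigma$ and to $\sigma'$,
gives isomorphisms
$$M(X)\oplus N\simeq M(\tilde X)\simeq M(X')\oplus N\, ,$$
where $N$ is the sum of two Tate twists of $M(Q\times C)$. The quadric
$Q$ is cellular and $C$ is a curve. Hence $N$ is a finite sum of Tate
twists of the unit motive and of the middle part $M_1(C)$ of $M(C)$. The
endomorphism ring of $M_1(C)$ is that of the Jacobian of $C$. With
coefficients in $R$, the endomorphism ring of each summand is thus a
finite $R$-algebra, and in particular is semi-local.

By a theorem of Evans \cite{Ev}, a module with semi-local endomorphism
ring can be cancelled from direct sums. This applies to motives: if $P$
is a motive, the functor $\mathrm{Hom}(P,-)$ embeds the category of
direct summands of $P$ fully faithfully into that of modules over
$\mathrm{End}(P)$. Taking $P=M(\tilde X)_R$, we cancel the summands of
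$N$ one after the other.
\end{proof}

\begin{rem}
This is reflected in the congruence of Theorem \ref{thm:comparison}. The
number $-5$ is congruent to $-1$ modulo $4$ and to $1$ modulo $3$. At
each of the primes $2$ and $3$, the two gluings are matched by a choice
of signs on $J$ and $\bar\Lambda$, but no choice works at both primes.
\end{rem}

\begin{thebibliography}{LLW10}

\bibitem[Bat99]{Bat}
V.~Batyrev, \emph{Birational Calabi--Yau $n$-folds have equal Betti
numbers}, New trends in algebraic geometry, London Math. Soc. Lecture
Note Ser., vol.~264, Cambridge Univ. Press, 1999, pp.~1--11.

\bibitem[Del71]{DelH}
P.~Deligne, \emph{Th\'eorie de Hodge. II}, Publ. Math. IH\'ES
\textbf{40} (1971), 5--57.

\bibitem[Del72]{DelK3}
P.~Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent.
Math. \textbf{15} (1972), 206--226.

\bibitem[DL99]{DL}
J.~Denef and F.~Loeser, \emph{Germs of arcs on singular algebraic
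varieties and motivic integration}, Invent. Math. \textbf{135} (1999),
201--232.

\bibitem[Eva73]{Ev}
E.~G. Evans, \emph{Krull--Schmidt and cancellation over local rings},
Pacific J. Math. \textbf{46} (1973), 115--121.

\bibitem[GM88]{GM}
M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer,
1988.

\bibitem[HL18]{HL}
B.~Hassett and K.-W. Lai, \emph{Cremona transformations and derived
equivalences of K3 surfaces}, Compos. Math. \textbf{154} (2018),
1508--1533.

\bibitem[Huy99]{Huy}
D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results},
Invent. Math. \textbf{135} (1999), 63--113.

\bibitem[Kan22]{Kan}
A.~Kanemitsu, \emph{Mukai pairs and simple $K$-equivalence}, Math. Z.
\textbf{302} (2022).

\bibitem[Kol89]{Kol}
J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. \textbf{113} (1989), 15--36.

\bibitem[KR22]{KR}
M.~Kapustka and M.~Rampazzo, \emph{Mukai duality via roofs of projective
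bundles}, Bull. Lond. Math. Soc. \textbf{54} (2022).

\bibitem[LLW10]{LLW}
Y.-P. Lee, H.-W. Lin, and C.-L. Wang, \emph{Flops, motives, and
invariance of quantum rings}, Ann. of Math. (2) \textbf{172} (2010),
243--290.

\bibitem[Man68]{Man}
Yu.~I. Manin, \emph{Correspondences, motifs and monoidal
transformations}, Mat. Sb. \textbf{77} (1968), 475--507.

\bibitem[McL20]{McL}
M.~McLean, \emph{Birational Calabi--Yau manifolds have the same small
quantum products}, Ann. of Math. (2) \textbf{191} (2020), 439--579.

\bibitem[Ott88]{Ott}
G.~Ottaviani, \emph{Spinor bundles on quadrics}, Trans. Amer. Math. Soc.
\textbf{307} (1988), 301--316.

\bibitem[Rie14]{Riess}
U.~Rie\ss, \emph{On the Chow ring of birational irreducible symplectic
varieties}, Manuscripta Math. \textbf{145} (2014), 473--501.

\bibitem[Ser89]{Serre}
J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem[Shi77]{Shi}
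T.~Shioda, \emph{Some remarks on abelian varieties}, J. Fac. Sci. Univ.
Tokyo Sect. IA Math. \textbf{24} (1977), 11--21.

\bibitem[SS26]{SS}
M.~Satriano and E.~Sundbo, \emph{$K$-equivalence and integral
cohomology}, arXiv:2601.22085.

\bibitem[Ter85]{Ter}
T.~Terasoma, \emph{Complete intersections with middle Picard number $1$
defined over $\QQ$}, Math. Z. \textbf{189} (1985), 289--296.

\bibitem[Voi03]{Voi}
C.~Voisin, \emph{Hodge theory and complex algebraic geometry. II},
Cambridge Univ. Press, 2003.

\bibitem[Wan02]{Wang}
C.-L. Wang, \emph{$K$-equivalence in birational geometry},
arXiv:math/0204160.

\bibitem[Zar17]{Zar}
M.~Zargar, \emph{Integration of Voevodsky motives}, arXiv:1711.02015.

\end{thebibliography}

\end{document}
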